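\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Convex functions and energy minimizing maps]
{Convex functions on subanalytic sets\\ and energy minimizing maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near any point of a compact subanalytic set there is a strongly convex
function on the ambient Euclidean space whose gradient flow preserves the set.
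It is constructed from a logarithmic radial vector field on a
manifold with corners. This field is unchanged by boundary blow-up, up to a
bounded error, and we evaluate it on resolutions of the configuration spaces of
the set.

As an application, the partial regularity theorem of Schoen and Uhlenbeck is
extended to all compact subanalytic targets, in particular to compact real
algebraic varieties with arbitrary singularities. An energy minimizing map from
a domain in $\R^m$ is continuous outside a closed set of dimension at most
$m-3.$ In this generality continuity cannot be improved to H\"older continuity,
even for $m=2.$
\end{abstract}
\maketitle

\section*{Introduction}
{\renewcommand{\theequation}{I.\arabic{equation}}

An energy minimizing map into a compact Riemannian manifold is regular outside
a closed set of codimension at least three. This is due to Morrey \cite{Mor}
for two-dimensional domains and to Schoen and Uhlenbeck \cite{SU} in general.
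Here we settle the corresponding problem when the target is a singular real
algebraic or analytic variety, or more generally any compact subanalytic set
$Y\subset\R^n.$ This includes complex projective varieties with the
Fubini--Study metric, and regions bounded by piecewise analytic obstacles.

If $\Omega\subset\R^m$ is open, a map $u\in W^{1,2}_{\mathrm{loc}}(\Omega;\R^n)$
with values in $Y$ almost everywhere is \emph{minimizing} if
\begin{equation}\label{E:min}
\int_K|\nabla u|^2\le\int_K|\nabla v|^2
\end{equation}
whenever $v$ is another such map and $v=u$ outside a compact set
$K\subset\Omega.$ Regularity for such maps is usually obtained either from
a Lipschitz retraction of a neighborhood onto the target or from a convex
function on the target. A variety need not admit such a retraction, and its
curvature need not be bounded above. The basic example is the horn
$\{(t,z)\in\R\times\R^2\;;\;|z|=t^2\},$ whose short loops cannot be filled
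within distances comparable to their length. The square of the Euclidean
distance to a singular point is also of no direct use. Its Hessian along $Y$
involves the second fundamental form, which can blow up like any power of that
distance.

Our first main result supplies a convex function adapted to the singularities.

\begin{thma}
Let $Y\subset\R^n$ be compact and subanalytic and let $p\in Y.$ There are a
closed ball $B$ centered at $p$ and a function $\Phi\in C^1(B),$ with
$\Phi(p)=0$ and $\nabla\Phi(p)=0,$ such that
\begin{equation}\label{E:monotone}
\pair{\nabla\Phi(z)-\nabla\Phi(x),z-x}\ge|z-x|^2,\quad x,z\in B,
\end{equation}
and $\nabla\Phi$ is tangent to the strata of a stratification of $\R^n$ near
$p$ which is compatible with $Y.$ The forward flow of $-\nabla\Phi$ is unique
and preserves $Y\cap B.$
\end{thma}

Our second main result is the application to minimizing maps.

\begin{thmb}
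Let $Y\subset\R^n$ be compact and subanalytic, let $m\ge2,$ and let $u$ be a
minimizing map from $\Omega\subset\R^m$ to $Y.$ Then $u$ is continuous outside
a relatively closed set $\Sigma\subset\Omega$ which is empty if $m=2,$ is
discrete if $m=3,$ and in general satisfies
\begin{equation}\label{E:dim}
\dim_{\mathcal H}\Sigma\le m-3.
\end{equation}
Moreover there are $\epsilon_0>0$ and a modulus of continuity $\omega,$
depending only on $Y$ and $m,$ such that a minimizing map on the unit ball
$B_1$ with $\int_{B_1}|\nabla u|^2\le\epsilon_0$ satisfies
$|u(x)-u(x')|\le\omega(|x-x'|)$ on $B_{1/2}.$
\end{thmb}

\noindent The bound \eqref{E:dim} is attained already for $Y=S^2$ \cite{BCL}.
Unlike in the smooth case, the modulus is not in general a power. Minimizing
discs in horns have only logarithmic moduli of continuity, with arbitrarily
small exponents (Example~\ref{X:horn}). Our proof does not give $\omega$
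explicitly, and we do not discuss regularity at $\pa\Omega.$

For one-dimensional domains the same function gives an analog of Whitehead's
theorem on convex neighborhoods. A \emph{geodesic} is a constant speed path in
$Y$ which locally minimizes length.

\begin{thmc}
Each point of a compact subanalytic set $Y$ has a basis of neighborhoods each
of which contains every shortest path in $Y$ between two of its points. The
sufficiently small balls about the point for the intrinsic metric are
contractible. The diameters of the non-constant closed geodesics in $Y$ have a
positive lower bound.
\end{thmc}

The construction of $\Phi$ starts from a logarithmic radial vector field.
Kottke and Melrose \cite{KM} attach to a manifold with corners a complex of cones lying in the b-normal
spaces of its faces. A b-map acts linearly on these cones, and a boundary
blow-up merely subdivides them. Our field can be viewed as the radial vector
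field of the complex, and does not depend on the blow-up, modulo bounded b-vector
fields. On a resolution of $Y^N$ it gives a motion of any $N$ points, each
within its own stratum, in which every mutual distance $s$ grows at the rate
\begin{equation}\label{E:rate}
\frac{d}{dt}\log s=\log\frac1s+O(1).
\end{equation}
The error is uniform over all configurations of $N$ points, although it is not
uniform in $N.$ The finiteness principle of Fefferman and Shvartsman \cite{FS}
allows us to pass from one fixed $N$ to a vector field, which is then corrected
to a gradient. Near $p$ the logarithm in \eqref{E:rate} dominates all the
bounded errors made along the way.

Several classes of singular targets have been treated before. The method of
Luckhaus \cite{Lu} applies to Lipschitz neighborhood retracts. Cones arising
from liquid crystals were studied by Lin \cite{Lin} and by Hardt and Lin
\cite{HL}, non-positively curved spaces by Gromov and Schoen \cite{GS} and by
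Korevaar and Schoen \cite{KS}, and discs in spaces with a quadratic
isoperimetric inequality by Lytchak and Wenger \cite{LW}. All of these
results give at least H\"older continuity on the regular set, so none can cover
a horn. We know of no earlier partial regularity theorem for general algebraic
targets. The closest result to Theorem A is Valette's Lipschitz conic structure
theorem \cite{Va}, which retracts a subanalytic germ by maps $r_s$ with
Lipschitz constant $Cs.$ For the maximum principle we need maps which contract
from the outset, and a flow which is a gradient. For a finite union of linear
subspaces, convex functions with tangential gradient are familiar from $N$-body
scattering, in the work of Graf \cite{Gr} and Derezi\'nski \cite{De}. Palamodov
\cite{Pal} proposed using resolution of singularities to build vector fields
with a one-sided derivative bound, for the instability problem in mechanics;
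see \cite{BP} for comments on that construction and \cite{Yu} for recent work
on that problem. The use of convex functions for harmonic maps is classical
\cite{HKW}. Our comparison maps adapt the skeleton construction of \cite{Lu},
and the dimension estimate follows the argument of Federer and Almgren as
presented in \cite{Si}.

Section~\ref{S:strat} states the results on subanalytic sets and on extension
which we use. The radial field is discussed in Section~\ref{S:radial}. In
Section~\ref{S:scales} we form a first approximation to $\Phi$ as a sum over
scales, and in Section~\ref{S:convex} we make its gradient tangent to the
strata. The gradient flow is studied in Section~\ref{S:flow}, completing
Theorem A. Section~\ref{S:comparison} contains two comparison arguments and the
proof of Theorem C. Theorem B is proved in Section~\ref{S:regularity}, which
ends with examples.
}

\section{Lipschitz stratifications}\label{S:strat}

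In this section we fix notation and state the known results that are needed.
After a translation and a dilation we may suppose that $p=0$ and that $Y$ lies
in the closed ball $X\subset\R^n$ of radius $1/2$ about the origin. The letters
$C$ and $c$ denote positive constants which may change from line to line. They
may depend on $Y,$ on $p$ and on the dimensions.

Consider a filtration by compact subanalytic sets
\begin{equation}\label{E:filtration}
\emptyset=X^{-1}\subset X^0\subset\dots\subset X^n=X
\end{equation}
in which each $S^k=X^k\setminus X^{k-1}$ is empty or a smooth submanifold of
dimension $k.$ For $x\in S^k$ put
\[
T_x=T_xS^k,\qquad \ell(x)=\dist(x,X^{k-1})\in(0,\infty],
\]
and let $P_x$ and $Q_x=I-P_x$ be the orthogonal projections onto $T_x$ and
$T_x^\perp.$ A vector field $\xi$ on a subset of $X$ is \emph{stratified} if
$\xi(x)\in T_x$ at every point. In particular it vanishes on $X^0.$

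\begin{thm}[Mostowski, Parusi\'nski]\label{T:lip}
There is a filtration \eqref{E:filtration}, with $0\in X^0$ and with $Y$ a
union of connected components of the $S^k,$ having the following property. If
$k\ge1$ and $X^{k-1}\subset A\subset X^k,$ every Lipschitz stratified field
$\xi$ on $A$ extends to a stratified field on $X$ with Lipschitz constant at
most $C\Lip\xi.$
\end{thm}

\noindent Such stratifications were introduced in \cite{Mo}. Their existence
for subanalytic sets, compatibly with finitely many subsets, is proved in
\cite{P2}; see also \cite{NV}. The extension property is
\cite[Proposition 1.5]{P1}, applied successively to $X^k,\dots,X^n.$ We fix
such a filtration from now on.

\begin{lem}\label{L:frames}
For $y\in S^k$ there are stratified fields $\xi_{y,v}$ on $X,$ depending
linearly on $v\in T_y,$ with
\[
\xi_{y,v}(y)=v,\qquad \Lip\xi_{y,v}\le C|v|/\ell(y).
\]
Furthermore
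\begin{equation}\label{E:gauss}
\|Q_z-Q_y\|\le C|z-y|/\ell(y),\quad y,z\in S^k.
\end{equation}
\end{lem}

\begin{proof}
There is nothing to prove if $k=0.$ Otherwise, for each $v$ in an orthonormal
basis of $T_y,$ extend the field which equals $v$ at $y$ and zero on $X^{k-1},$
and take linear combinations. Since $\xi_{y,v}(z)\in T_z,$ the distance from a
unit vector $v\in T_y$ to $T_z$ is at most $C|z-y|/\ell(y).$ The two spaces
have the same dimension, so \eqref{E:gauss} follows.
\end{proof}

We need three further facts about subanalytic sets. The first is uniform
finiteness \cite{BM}: there is a number $N_0$ such that the intersection of
any $X^k$ with any affine subspace has at most $N_0$ connected components. The
other two are the following.

\begin{thm}[Kurdyka \cite{Ku}]\label{T:pancake}
A bounded subanalytic set is a finite union of sets $R$ in each of which any
two points $x,z$ can be joined by a rectifiable path of length at most
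$C|z-x|.$
\end{thm}

\begin{thm}[Hironaka]\label{T:rect}
Let $Z\subset\R^q$ be bounded and subanalytic and let $f_1,\dots,f_l$ be
polynomials. Then $Z$ is a finite union of sets $\beta((0,1]^d),$ with $\beta$
analytic near $[0,1]^d,$ such that each $f_j\circ\beta$ is either identically
zero or of the form $\pm a(x)x^\alpha$ with $a$ analytic and positive on
$[0,1]^d.$
\end{thm}

\noindent To obtain this form, first apply the rectilinearization theorem
\cite[Theorem 0.2]{BM}, so that the preimage of $Z$ in each chart is a union of
quadrants. Then apply \cite[Theorem 4.4]{BM} to the product of the coordinates
and the non-zero pull-backs of the $f_j.$ The preimage of $Z$ is still a union
of quadrants, and we restrict to each of them.

Finally we recall two extension theorems.

\begin{thm}[Fefferman--Shvartsman \cite{FS}]\label{T:FS}
Let $F$ assign a non-empty compact convex subset of $\R^n$ to each point of a
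metric space. If the restriction of $F$ to every set of at most $2^n$ points
has a selection with Lipschitz constant $\lambda,$ then $F$ has a selection
with Lipschitz constant $C(n)\lambda.$
\end{thm}

\begin{thm}[Whitney; see {\cite[Chapter VI]{St}}]\label{T:whitney}
Let $A\subset\R^n$ be bounded and let $H:A\to\R^n$ be Lipschitz, with
$|\pair{H(x),z-x}|\le C|z-x|^2$ for $x,z\in A.$ Then there is
$h\in C^{1,1}(\R^n)$ with $h=0$ and $\nabla h=H$ on $A.$
\end{thm}

\section{The radial field of a monoidal complex}\label{S:radial}

Near a corner with boundary defining functions $x_1,\dots,x_d,$ the cone of the
basic monoidal complex of \cite{KM} is spanned by the b-normal vectors
$x_i\pa_{x_i}.$ An interior point determines the element of this cone with
coordinates $\log(1/x_i),$ and hence a tangent vector at that point. The
resulting \emph{radial field} on the model $(0,1]^d$ is
\begin{equation}\label{E:radial}
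\cE=\sum_{i=1}^d\log(1/x_i)\,x_i\pa_{x_i}.
\end{equation}
It is the velocity at $t=0$ of the path $(x_1^{1-t},\dots,x_d^{1-t}),$ which
stays in $(0,1]^d$ for $|t|<1.$

A b-map acts on the cones through its matrix of exponents, and it acts on
logarithmic positions through the same matrix, up to a bounded error. So it
takes radial field to radial field. It is enough to state this for one
component, that is, for a b-map to the half-line.

\begin{lem}[Naturality]\label{L:natural}
If $f=a(x)x^\alpha$ with $a$ smooth and positive on $[0,1]^d,$ then
\[
\cE f=f\big(\log(1/f)+O(1)\big)\quad\text{on }(0,1]^d.
\]
\end{lem}

\begin{proof}
We have
\[
\cE\log f=\sum_i\alpha_i\log(1/x_i)+\cE\log a
=\log(1/f)+\log a+\cE\log a.
\]
The last two terms are bounded, since $x_i\log(1/x_i)$ is bounded.
\end{proof}

The exponents do not appear in the conclusion. Thus a single vector serves for
every function which the resolution has made monomial. We apply this to the
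differences of coordinates on a configuration space.

\begin{prop}[Expansion of configurations]\label{P:config}
For each $N$ there is a constant $C$ such that any $x_1,\dots,x_N\in X$ carry
vectors $v_i\in T_{x_i}$ with
\begin{equation}\label{E:config}
\Big|v_i-v_j-(x_i-x_j)\log\frac1{|x_i-x_j|}\Big|\le C|x_i-x_j|.
\end{equation}
\end{prop}

\begin{proof}
The configuration lies in one of finitely many products
$Z=S^{k_1}\times\dots\times S^{k_N}.$ Apply Theorem~\ref{T:rect} to $Z$ and to
the components $f$ of all the differences $x_i-x_j.$ Write the configuration as
$\beta(x)$ and let $(v_1,\dots,v_N)=\beta_*\cE(x).$ This is the velocity of a
path in $Z,$ so $v_i\in T_{x_i}.$ By Lemma~\ref{L:natural}, the component of
$v_i-v_j$ corresponding to $f$ is $f\log(1/|f|)+O(|f|),$ and it is zero if
$f\circ\beta\equiv0.$ With $s=|x_i-x_j|\ge|f|$ we have $|f|\log(s/|f|)\le s,$
so this component is $f\log(1/s)+O(s).$
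\end{proof}

\section{Quadratic models at each scale}\label{S:scales}

No vector field satisfies \eqref{E:config} for all pairs of points, since the
rate of expansion along a stratum has to stay finite. In this section we
construct a function whose gradient expands, at each scale, only the directions
normal to the stratum that is visible at that scale.

Fix
\[
N=2^n+1,\qquad M=N+3,\qquad \cR=\{e^{-j}\;;\;j=0,1,2,\dots\}.
\]
For $r\in\cR$ choose a maximal $r$-separated set $\Lambda_r\subset X.$ Choose
smooth functions $\varphi_a\ge0,$ $a\in\Lambda_r,$ supported in $B(a,2r),$ with
sum $1$ near $X$ and with $|\nabla^j\varphi_a|\le Cr^{-j}$ for $j\le2.$ Their
supports have bounded overlap.

Put $d_k=\dist(\cdot,X^k),$ so $d_{-1}=\infty$ and $d_n=0$ on $X.$ For
$a\in\Lambda_r$ let $k(a)$ be the least $k$ with $d_k(a)\le Mr,$ and let $c_a$
be a nearest point of $X^{k(a)}$ to $a.$ Then $c_a\in S^{k(a)}.$ Set
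\[
q_a(z)=\tfrac12|Q_{c_a}(z-c_a)|^2,\qquad
\Phi_r=\sum_{a\in\Lambda_r}\varphi_aq_a,\qquad
\Phi_*=\sum_{r\in\cR}\Phi_r.
\]
On $X$ we have
\begin{equation}\label{E:crude}
|\nabla^j\Phi_r|\le Cr^{2-j},\quad j\le2,
\end{equation}
so $\Phi_*\in C^1(X).$ At any given point the errors made by patching turn out
to be summable over the scales.

\begin{lem}[Summable errors]\label{L:scales}
For $x\in X$ and $r\in\cR$ there are an orthogonal projection $Q(x,r),$ a
number $\kappa(x,r)\ge0,$ and stratified fields $\xi^{x,r}_v$ on $X$ depending
linearly on $v\in\R^n,$ such that for all $z\in X$ with $|z-x|\le Nr,$
\begin{enumerate}
\item[(i)] $\|\nabla^2\Phi_r(z)-Q(x,r)\|\le C\kappa(x,r);$
\item[(ii)] $|\xi^{x,r}_v(z)-(I-Q(x,r))v|\le C\kappa(x,r)|v|$ and
$\Lip\xi^{x,r}_v\le C\kappa(x,r)|v|/r;$
\item[(iii)] $\sum_{r\in\cR}\kappa(x,r)\le C;$
\item[(iv)] $Q(x,r)=I$ if $r\ge|x|.$
\end{enumerate}
\end{lem}

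\begin{proof}
Let $K\ge16M$ be a large constant, to be fixed below, and let $k$ be the least
index with $d_k(x)\le r.$ Call $r$ \emph{exceptional} if $d_{k-1}(x)\le Kr.$ In
that case $r<d_{k-1}(x)\le Kr,$ so there are at most $n(1+\log K)$ exceptional
scales. For these take $Q(x,r)=I,$ $\xi^{x,r}_v=0$ and $\kappa=1,$ and use
\eqref{E:crude}.

Suppose $r$ is not exceptional. Let $y$ be a nearest point of $X^k$ to $x,$
chosen depending only on $x$ and $k.$ Then $y\in S^k$ and
$\ell(y)\ge d_{k-1}(x)/2>Kr/2.$ Let $F$ be the set of isolated points of
$X^k\cap(y+T_y^\perp),$ which has at most $N_0$ elements. Define
\[
Q(x,r)=Q_y,\qquad \xi^{x,r}_v=\xi_{y,P_yv},\qquad
\kappa(x,r)=\frac r{d_{k-1}(x)}+\sum_{w\in F,\ |w-y|\le Kr}\frac{|w-y|}r.
\]
For each $k,$ the sum of $\kappa$ over the corresponding scales is bounded by
$N_0+1$ geometric series, which proves (iii). If $r\ge|x|$ then $k=0,$ because
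$0\in X^0,$ and this gives (iv). Property (ii) follows from
Lemma~\ref{L:frames}, since $|z-y|\le(N+1)r.$

It remains to prove (i). If $z$ lies in the support of $\varphi_a$ then
$|a-x|\le(N+2)r.$ Hence $d_k(a)\le Mr<d_{k-1}(a),$ so $k(a)=k.$ Thus
$c_a\in S^k$ and $|c_a-y|\le2Mr.$ We claim that
\begin{equation}\label{E:flat}
\|Q_{c_a}-Q_y\|\le C\kappa,\qquad |Q_y(c_a-y)|\le C\kappa r.
\end{equation}
The first inequality follows from \eqref{E:gauss}. If $k=0$ the second holds
because $c_a\in F.$

For $k\ge1,$ the closed ball of radius $7Mr$ about $y$ does not meet $X^{k-1},$
so its intersection with $S^k$ is compact. By \eqref{E:gauss}, any vector
$\eta$ tangent to $S^k$ at a point of this ball satisfies
$|Q_y\eta|\le Cr|\eta|/\ell(y).$ Fix $K$ so large that this is at most
$|\eta|/2.$ Then $w\mapsto P_y(w-y)$ is a local diffeomorphism from this part
of $S^k$ to $T_y,$ and lifting a path at most doubles its length. The segment
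from $P_y(c_a-y)$ to $0$ therefore lifts to a path in $S^k$ which starts at
$c_a,$ has length at most $4Mr,$ and stays within $6Mr$ of $y.$ Its endpoint
$w$ belongs to $F,$ and $|Q_y(c_a-w)|\le Cr^2/\ell(y).$ So
\[
|Q_y(c_a-y)|\le|w-y|+Cr^2/\ell(y)\le C\kappa r,
\]
which proves \eqref{E:flat}.

Now put $q(z)=\frac12|Q_y(z-y)|^2.$ From \eqref{E:flat},
$|\nabla^j(q_a-q)(z)|\le C\kappa r^{2-j}$ for $j\le2.$ Since
$\Phi_r-q=\sum_a\varphi_a(q_a-q)$ near $X,$ and $\nabla^2q=Q_y,$ we obtain (i).
\end{proof}

\begin{cor}\label{C:increments}
For distinct $x,z\in X,$ with $s=|z-x|,$
\begin{align}
|\nabla\Phi_*(z)-\nabla\Phi_*(x)|&\le\Big(\log\frac1s+C\Big)s,\label{E:upper}\\
\pair{\nabla\Phi_*(z)-\nabla\Phi_*(x),z-x}
&\ge\Big(\log\frac1{\max(|x|,s)}-C\Big)s^2.\label{E:lower}
\end{align}
\end{cor}

\begin{proof}
Use \eqref{E:crude} for the scales $r<s,$ and (i) and (iii) for the others.
This gives
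\[
\nabla\Phi_*(z)-\nabla\Phi_*(x)=\sum_{r\ge s}Q(x,r)(z-x)+O(s).
\]
The sum has $\log(1/s)+O(1)$ terms. Each $Q(x,r)$ is a non-negative matrix of
norm at most one, and it equals $I$ when $r\ge|x|.$
\end{proof}

\section{Convex functions with stratified gradient}\label{S:convex}

The gradient of $\Phi_*$ need not be stratified. We correct it in two steps,
first as a vector field and then as a gradient. Both corrections are Lipschitz,
so they change only the constants in Corollary~\ref{C:increments}.

\begin{prop}[Stratified field]\label{P:field}
There is a stratified field $V$ on $X$ such that $V-\nabla\Phi_*$ is Lipschitz.
\end{prop}

\begin{proof}
We first solve the problem, with a uniform constant, on any set $F\subset X$
which contains $0$ and has at most $N$ points. For $r\in\cR,$ divide $F$ into
clusters by joining two points whenever their distance is at most $r,$ and
choose a point in each cluster. For $x\in F$ let $o=o_r(x)$ be the point chosen
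in its cluster, so $|x-o|\le Nr.$ Set
\[
w_r(x)=\xi^{o,r}_{x-o}(x)\in T_x.
\]
By Lemma~\ref{L:scales}, $|w_r|\le Cr.$ So $w=\sum_rw_r$ is a stratified field
on $F.$

Take $x,z\in F$ with $s=|z-x|>0.$ If $r\ge s$ they lie in the same cluster.
Omitting the superscripts, we find from Lemma~\ref{L:scales}(ii) that
\begin{align*}
w_r(z)-w_r(x)&=\xi_{z-x}(z)+\big(\xi_{x-o}(z)-\xi_{x-o}(x)\big)\\
&=(I-Q(o,r))(z-x)+O(\kappa(o,r)s).
\end{align*}
By Lemma~\ref{L:scales}(i),
\[
\nabla\Phi_r(z)-\nabla\Phi_r(x)=Q(o,r)(z-x)+O(\kappa(o,r)s).
\]
When these are added the projections cancel. The point $o$ depends on $r$ but
always lies in $F,$ so the errors sum to $O(s)$ by
Lemma~\ref{L:scales}(iii). The scales $r<s$ also contribute $O(s).$ Hence
\[
(\nabla\Phi_*+w)(z)-(\nabla\Phi_*+w)(x)=(z-x)\log(1/s)+O(s).
\]
Let $v$ be the stratified field on $F$ given by Proposition~\ref{P:config}.
Comparison with \eqref{E:config} shows that $G=(v-w)-\nabla\Phi_*$ has
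Lipschitz constant at most $C,$ independently of $F.$ Since $T_0=\{0\}$ we have
$G(0)=-\nabla\Phi_*(0).$ So $|G|\le C_1$ with $C_1$ independent of $F.$

The compact convex sets
\[
\{G\in\R^n\;;\;G+\nabla\Phi_*(x)\in T_x,\ |G|\le C_1\},\quad x\in X,
\]
are therefore non-empty, and they satisfy the hypothesis of
Theorem~\ref{T:FS}. Adding a Lipschitz selection to $\nabla\Phi_*$ gives $V.$
\end{proof}

A stratum may have several nearly parallel sheets, and the normal derivative of
a correction cannot be prescribed on all of them while its values are held at
zero. We use Theorem~\ref{T:pancake} to deal with one sheet at a time.

\begin{prop}[Stratified gradient]\label{P:gradient}
There is $h\in C^{1,1}(\R^n)$ such that $\nabla(\Phi_*+h)$ is stratified
on $X.$
\end{prop}

\begin{proof}
Decompose each of $S^1,\dots,S^n$ by Theorem~\ref{T:pancake}, and list the
pieces as $R_1,\dots,R_J,$ those of $S^k$ before those of $S^{k+1}.$ Put
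$A_0=X^0$ and $A_i=A_{i-1}\cup R_i.$ We construct $h_i\in C^{1,1}(\R^n)$ and
stratified fields $V_i$ on $X$ such that
\begin{equation}\label{E:induct}
G_i=V_i-\nabla(\Phi_*+h_i)\ \text{ is Lipschitz on $X$ and vanishes on }A_i.
\end{equation}
Since $A_J=X,$ the function $h=h_J$ then proves the result. To start, take
$V_0=V$ and a smooth compactly supported $h_0$ with
$\nabla h_0=-\nabla\Phi_*$ on the finite set $X^0.$

Assume \eqref{E:induct} for $i-1,$ and write $A=A_{i-1},$ $G=G_{i-1}$ and
$R=R_i\subset S^k.$ Then $X^{k-1}\subset A\subset X^k,$ and so
\begin{equation}\label{E:Gsmall}
|G(x)|\le C\dist(x,A)\le C\ell(x),\quad x\in R.
\end{equation}
We check that $H(x)=Q_xG(x)$ satisfies the hypotheses of
Theorem~\ref{T:whitney} on $A\cup R.$ It vanishes on $A,$ so if one of the two
points lies in $A$ both conditions follow from the first inequality in
\eqref{E:Gsmall}. If $x,z\in R,$ then \eqref{E:gauss} and \eqref{E:Gsmall} give
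\[
|H(x)-H(z)|\le\|Q_x-Q_z\|\,|G(x)|+|G(x)-G(z)|\le C|z-x|.
\]
Join $x$ to $z$ by a path $\gamma$ in $R$ of length at most $C|z-x|,$
parametrized by arc length. Since $Q_\gamma\gamma'=0$ almost everywhere,
\[
|Q_x(z-x)|\le\int\|Q_x-Q_{\gamma(t)}\|\,dt\le C|z-x|^2/\ell(x).
\]
With \eqref{E:Gsmall} this gives $|\pair{H(x),z-x}|\le C|z-x|^2.$

Thus there is $h'\in C^{1,1}(\R^n)$ with $\nabla h'=H$ on $A\cup R.$ On this
set the Lipschitz field $G-\nabla h'$ equals $P_xG(x),$ so it is stratified
there. By Theorem~\ref{T:lip}, its restriction to $A\cup R$ extends to a
Lipschitz stratified field $\xi$ on $X.$ Then $h_i=h_{i-1}+h'$ and
$V_i=V_{i-1}-\xi$ satisfy \eqref{E:induct}.
\end{proof}

\section{Contraction and truncation}\label{S:flow}

Let $\Phi=\Phi_*+h,$ with a constant subtracted so that $\Phi(0)=0.$ Its
gradient is stratified, so $\nabla\Phi(0)=0,$ and it satisfies
\eqref{E:upper} and \eqref{E:lower}. Applying these with $x=0$ and integrating
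along rays, we can choose $\rho<1/e$ so small that on the closed ball $B$ of
radius $\rho$ about $0$ the inequality \eqref{E:monotone} holds and
\begin{equation}\label{E:size}
|\nabla\Phi(y)|\le2|y|\log\frac1{|y|},\qquad
\tfrac12|y|^2\le\tfrac14|y|^2\log\frac1{|y|}\le\Phi(y)\le|y|.
\end{equation}
In particular
\begin{equation}\label{E:loglog}
|\nabla\Phi|^2\le16\,\Phi\log(1/\Phi)\quad\text{on }B\setminus\{0\}.
\end{equation}

\begin{proof}[Proof of Theorem A]
Only the assertions about the flow remain. By \eqref{E:upper}, $\nabla\Phi$
satisfies Osgood's condition, so its integral curves are unique in both
directions of time. By \eqref{E:monotone} the forward flow $\psi_t$ of
$-\nabla\Phi$ preserves $B,$ fixes $0,$ and satisfies
\begin{equation}\label{E:contract}
|\psi_t(z)-\psi_t(x)|\le e^{-t}|z-x|,\quad t\ge0.
\end{equation}
The restriction of $\nabla\Phi$ to $S^k$ is a continuous tangent field, so by
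Peano's theorem it has an integral curve in $S^k$ through each point. By
uniqueness, the set of times at which a trajectory lies in a given component of
a given $S^k$ is open. These sets partition $[0,\infty),$ so each trajectory
stays in one component. Hence $\psi_t$ preserves $Y\cap B.$
\end{proof}

The flow is not known to be differentiable. The following inequality takes the
place of the chain rule.

\begin{lem}\label{L:chain}
If $y(s)\in B$ and $\tau(s)\ge0$ are absolutely continuous, then so is
$\psi_\tau(y),$ and almost everywhere
\begin{equation}\label{E:chain}
\big|(\psi_\tau(y))'\big|\le e^{-\tau}\,|y'-\tau'\nabla\Phi(y)|.
\end{equation}
\end{lem}

\begin{proof}
The map $(t,y)\mapsto\psi_t(y)$ is Lipschitz on $[0,\infty)\times B,$ which
gives the first assertion. Let $s$ be a point at which all three paths are
differentiable. If $\tau'(s)=0,$ replacing $\tau(s+t)$ by $\tau(s)$ makes an
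error $o(t),$ and \eqref{E:chain} follows from \eqref{E:contract}. Otherwise
let $t\to0$ from the side on which $\sigma=\tau(s+t)-\tau(s)$ is positive. By
the semigroup property and \eqref{E:contract},
\[
\big|\psi_{\tau(s+t)}(y(s+t))-\psi_{\tau(s)}(y(s))\big|
\le e^{-\tau(s)}\big|\psi_\sigma(y(s+t))-y(s)\big|.
\]
Now use $\psi_\sigma(y)=y-\sigma\nabla\Phi(y)+o(\sigma),$ which holds uniformly
on $B.$
\end{proof}

Put
\[
b=\rho^2/8,\qquad D=\{y\in B\;;\;\Phi(y)<b\}.
\]
By \eqref{E:size}, the set $\{\Phi\le2b\}$ lies in the interior of $B.$ We now
collapse the complement of $D$ to a point without increasing any distance, in a
way suggested by Sharafutdinov's retraction \cite{Sh}.

\begin{prop}[Truncation]\label{P:truncation}
There are $\rho_1>0$ and a $1$-Lipschitz map $\pi:\R^n\to\R^n$ with
$\pi(Y)\subset Y,$ such that $\pi(y)=y$ for $|y|\le\rho_1$ and $\pi=0$
outside $D.$
\end{prop}

\begin{proof}
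Define $\tau:[0,b)\to[0,\infty)$ by
\[
e^{-\tau(t)}=\min\Big(1,\ \frac1{16}\int_t^b\frac{ds}{s\log(1/s)}\Big).
\]
The integral diverges at $t=0,$ so $\tau$ vanishes near $0,$ and
$\tau(t)\to\infty$ as $t\to b.$ By \eqref{E:loglog},
\[
0\le\tau'(\Phi)|\nabla\Phi|^2\le e^{\tau(\Phi)}
\]
wherever $\tau'$ exists. Set $\pi(y)=\psi_{\tau(\Phi(y))}(y)$ on $D,$ and
$\pi=0$ elsewhere. This map is continuous by \eqref{E:contract}, preserves $Y,$
and is the identity near $0.$ Along a segment in $D,$ Lemma~\ref{L:chain} gives
\[
|\pi(y)'|\le e^{-\tau}\big|y'-\tau'(\Phi)\pair{\nabla\Phi,y'}\nabla\Phi\big|
\le e^{-\tau}\max\big(1,\tau'(\Phi)|\nabla\Phi|^2\big)|y'|\le|y'|
\]
almost everywhere. Since $\pi$ is continuous and is constant outside the open
set $D,$ it is $1$-Lipschitz.
\end{proof}

\section{Comparison maps}\label{S:comparison}

In this section the flow and the truncation are each used to produce
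competitors in \eqref{E:min}. Choose a smooth non-decreasing function $\theta$
with $\theta(t)=t$ for $t\le b$ and $\theta$ constant for $t\ge2b.$ Let
$\Psi=\theta\circ\Phi$ on $B,$ extended by the constant $\theta(2b)$ to $\R^n.$
Then $\Psi$ is $C^1$ and Lipschitz, $\Psi(0)=0,$ and by \eqref{E:size}
\begin{equation}\label{E:Psi}
\Psi(y)\ge b|y|^2,\quad y\in Y.
\end{equation}

\begin{lem}[Subharmonicity]\label{L:sub}
If $u$ is minimizing on $\Omega\subset\R^m,$ $m\ge1,$ then in the sense of
distributions
\begin{equation}\label{E:sub}
\Delta(\Psi\circ u)\ge|\nabla u|^2-C|\nabla u|^2\,1_{\{u\notin D\}}.
\end{equation}
\end{lem}

\begin{proof}
Regard $\theta'(\Phi)$ and $\theta''(\Phi)$ as Lipschitz functions on $\R^n$
supported in the interior of $B.$ Take $0\le\eta\in C^\infty_c(\Omega)$ and put
$\zeta=\eta\,\theta'(\Phi(u)).$ For $t\ge0$ define $u_t=\psi_{t\zeta}(u)$ where
$u\in B,$ and $u_t=u$ elsewhere. This is a Lipschitz function of $(t\eta,u)$
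with values in $Y,$ so it is admissible in \eqref{E:min}. Apply
Lemma~\ref{L:chain} on almost every line parallel to a coordinate axis. Where
$u\in B$ it gives
\[
|\nabla u_t|^2\le|\nabla u|^2
-2t\big(\zeta|\nabla u|^2+\nabla\zeta\cdot\nabla(\Phi\circ u)\big)
+Ct^2\big(|\nabla u|^2+|\nabla\zeta|^2\big),
\]
with $C$ depending on $\eta,$ and elsewhere $\nabla u_t=\nabla u.$ Letting
$t\downarrow0$ in \eqref{E:min}, we obtain
\[
\int\eta\,\theta'(\Phi(u))|\nabla u|^2
+\eta\,\theta''(\Phi(u))|\nabla(\Phi\circ u)|^2
+\nabla\eta\cdot\nabla(\Psi\circ u)\le0.
\]
On $D$ we have $\theta'(\Phi)=1$ and $\theta''(\Phi)=0.$ Elsewhere
$\theta'(\Phi)\ge0$ and $\theta''(\Phi)|\nabla\Phi|^2$ is bounded. This proves
\eqref{E:sub}.
\end{proof}

\begin{proof}[Proof of Theorem C]
A geodesic $\gamma$ minimizes energy on short intervals. So if it lies in $D$
then $(\Phi\circ\gamma)''\ge|\gamma'|^2,$ by Lemma~\ref{L:sub}. In particular a
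closed geodesic in $D$ is constant. Such a set $D$ exists about each point of
$Y,$ and a Lebesgue number of this covering bounds the diameters of
non-constant closed geodesics from below.

By \eqref{E:size} and \eqref{E:contract}, the trajectory from $y\in Y\cap B$ to
$0$ has length at most $2|y|(1+\log(1/|y|)).$ So for small $a>0$ every shortest
path with endpoints in $U_a=\{y\in Y\cap B\;;\;\Phi(y)<a\}$ is short enough to
lie in $D.$ Since $\Phi$ is convex along it, it lies in $U_a.$ These sets form
a basis of neighborhoods of $0.$

Finally, $\psi_t$ fixes $0$ and does not increase lengths. So it preserves each
intrinsic ball about $0$ of radius at most $\rho,$ and contracts that ball to
$0$ as $t\to\infty.$
\end{proof}

To use \eqref{E:sub} we must estimate the energy of the part of the map which
lies outside $D.$ From now on $m\ge2,$ and $L=2^l$ is a fixed power of two with
$L>3\sqrt m.$ We write $B_r(x)$ for open balls in the domain, and $B_r$ when
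$x=0.$

\begin{lem}[Energy outside $D$]\label{L:far}
Let $u$ be minimizing on $B_L,$ let $y_0\in\R^n$ satisfy $|y_0|\le\rho_1/2,$and put
\[
E=\int_{B_L}|\nabla u|^2<\infty,\qquad W=\int_{B_L}|u-y_0|^2.
\]
Then
\begin{equation}\label{E:far}
\int_{B_1\cap\{u\notin D\}}|\nabla u|^2\le C\big(W+\sqrt{WE}\big)^{1/m}E.
\end{equation}
\end{lem}

\begin{proof}
We may assume $W>0.$ Let $\lambda=C_2(W+\sqrt{WE})^{1/m},$ where $C_2$ is fixed
below. If $\lambda>1/8$ then \eqref{E:far} is trivial, so suppose
$\lambda\le1/8.$

Consider the cubical grid of mesh $\lambda$ with a vertex at
$z\in[0,\lambda]^m.$ Let $\Gamma_j$ be the union of its $j$-dimensional faces
contained in $[-3,3]^m.$ For almost every $z,$ the restriction of $u$ to each
face lies in $W^{1,2},$ takes values in $Y,$ and is the trace of its
restriction to each larger face. By Fubini's theorem we can choose such a $z$
with
\begin{equation}\label{E:grid}
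\sum_{j=1}^m\lambda^{m-j}\int_{\Gamma_j}|\nabla u|^2\le CE,\qquad
\lambda^{m-1}\int_{\Gamma_1}|u-y_0|^2\le CW.
\end{equation}
On an interval of length $\lambda$ one has
$\sup|f|^2\le\lambda^{-1}\|f\|_2^2+2\|f\|_2\|f'\|_2.$ Hence
\[
\sup_{\Gamma_1}|u-y_0|^2\le C\lambda^{-m}\big(W+\sqrt{WE}\big)=CC_2^{-m}.
\]
Fix $C_2$ so that this is at most $\rho_1^2/4.$ Then
\begin{equation}\label{E:agree}
\pi\circ u=u\quad\text{on }\Gamma_1.
\end{equation}

Let $K_i=z+[-i\lambda,i\lambda]^m.$ There are at least $1/(2\lambda)$ integers
$i$ with $5/4\le i\lambda\le2,$ and for these
$B_1\subset K_i\subset K_{i+1}\subset[-3,3]^m.$ By \eqref{E:grid}, for one of
them the closed layer $A$ between $\pa K_i$ and $\pa K_{i+1}$ satisfies
\begin{equation}\label{E:layer}
\sum_{j=2}^m\lambda^{m-j}\int_{\Gamma_j\cap A}|\nabla u|^2\le C\lambda E.
\end{equation}

Define $v=\pi\circ u$ on $K_i$ and on the faces of $\pa K_i.$ Define $v=u$
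outside $K_{i+1}$ and on the faces of $\pa K_{i+1}.$ On the remaining faces of
$A$ of dimension at most two put $v=u.$ These definitions are compatible, by
\eqref{E:agree}. On the remaining faces of dimension $j=3,\dots,m,$ taken in
increasing order, extend $v$ from the boundary to be homogeneous of degree zero
about the center. Since $j\ge3,$ the energy of this extension is at most
$C\lambda$ times the energy on the boundary of the face.

The traces match across faces, so $v$ is a $W^{1,2}$ map with values in $Y.$ By
induction on $j$ and \eqref{E:layer}, $\int_A|\nabla v|^2\le C\lambda E.$
Almost everywhere $|\nabla(\pi\circ u)|\le|\nabla u|,$ and
$\nabla(\pi\circ u)=0$ where $u\notin D.$ So \eqref{E:min} gives
\[
\int_{K_{i+1}}|\nabla u|^2
\le\int_{K_i\cap\{u\in D\}}|\nabla u|^2+C\lambda E,
\]
which implies \eqref{E:far}.
\end{proof}

\section{Partial regularity}\label{S:regularity}

We now combine the two comparison lemmas. For a minimizing map put
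\[
e(x,r)=r^{2-m}\int_{B_r(x)}|\nabla u|^2.
\]
Variations of the domain alone, which make no use of the structure of the
target, give the monotonicity formula \cite[\S2.4]{Si}
\begin{equation}\label{E:mono}
e(x,r)-e(x,s)=2\int_{B_r(x)\setminus B_s(x)}
\frac{|(x'-x)\cdot\nabla u(x')|^2}{|x'-x|^m}\,dx',\quad s<r.
\end{equation}
So the density $\Theta(x)=\lim_{r\to0}e(x,r)$ exists.

The means of $u$ over small balls may drift along a horn, and there is no
geometric decay of $e(x,r)$ to control this. We control the means of
$\Psi\circ u$ instead. Let $\chi$ be a smooth radial probability density which
is positive on $B_1$ and zero elsewhere, and set
\[
\chi_r=r^{-m}\chi(\cdot/r),\qquad \mu(x,r)=\big(\chi_r*(\Psi\circ u)\big)(x).
\]

\begin{lem}\label{L:step}
Suppose $B_{Lr}(x)\Subset\Omega$ and $|y_0|\le\rho_1/2.$ With $E=e(x,Lr)$ and
$W=r^{-m}\int_{B_{Lr}(x)}|u-y_0|^2,$
\begin{equation}\label{E:step}
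\mu(x,r/2)+c\,e(x,r/2)\le\mu(x,r)+C\big(W+\sqrt{WE}\big)^{1/m}E.
\end{equation}
If $\mu(x,r)\le b\rho_1^2/4$ then
\begin{equation}\label{E:step2}
\mu(x,r/2)+c\,e(x,r/2)\le\mu(x,r)+C\,e(x,Lr)^{1+1/m}.
\end{equation}
\end{lem}

\begin{proof}
By scaling, take $x=0$ and $r=1.$ Let $g$ be the smooth radial solution of
$\Delta g=\chi-\chi_{1/2}$ which vanishes outside $B_1.$ For $0<t<1$ the mass
of $\chi$ in $B_t$ is less than that of $\chi_{1/2},$ so $g$ is strictly
decreasing in the radius there. Thus $g\ge0,$ and $g\ge c$ on $B_{1/2}.$ Pair
\eqref{E:sub} with $g.$ The left side is $\mu(0,1)-\mu(0,1/2),$ and
Lemma~\ref{L:far} gives \eqref{E:step}.

For \eqref{E:step2} take $y_0=\int\chi u.$ By \eqref{E:Psi} and Jensen's
inequality, $|y_0|^2\le\mu(0,1)/b\le\rho_1^2/4.$ By Poincar\'e's inequality,
$W\le CE.$
\end{proof}

In the next statement the point $p$ is arbitrary, and $r_0=1/(8L^2).$

\begin{prop}[Maps close to a constant]\label{P:close}
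Given $p\in Y$ and $\Lambda,\eta>0,$ there is $\delta>0$ with the following
property. If $u$ is minimizing on $B_1$ with
\[
\int_{B_1}|\nabla u|^2\le\Lambda,\qquad \int_{B_1}|u-p|^2\le\delta,
\]
then $|u-p|\le\eta$ almost everywhere on $B_{1/2},$ and
\begin{equation}\label{E:summable}
\sum_{j\ge1}e(x,2^{-j}r_0)\le\eta\quad\text{for all }x\in B_{1/2}.
\end{equation}
In particular $\Theta=0$ on $B_{1/2}.$
\end{prop}

\begin{proof}
Normalize $p$ and $Y$ as in Section~\ref{S:strat}. Write $o(1)$ for quantities
which tend to zero with $\delta,$ uniformly in $u$ and in $x\in B_{1/2}.$ Since
$\Psi$ is Lipschitz and $\Psi(0)=0,$ we have $\mu(x,r)=o(1)$ for each fixed
$r\le1/2.$ Applying \eqref{E:step} with $r=1/(4L)$ and $y_0=0$ shows that
\[
\epsilon:=e(x,Lr_0)=o(1).
\]

Put $r_j=2^{-j}r_0,$ $e_j=e(x,r_j)$ and $\mu_j=\mu(x,r_j).$ We claim that, for
small $\delta$ and with $c$ as in \eqref{E:step2},
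\begin{equation}\label{E:iteration}
\mu_J+\frac c2\sum_{j=1}^Je_j\le\mu_0+\epsilon,\quad J\ge0.
\end{equation}
This is clear for $J=0.$ We may assume $\mu_0+\epsilon\le b\rho_1^2/4.$ If
\eqref{E:iteration} holds for all indices less than $J,$ then \eqref{E:step2}
applies with $r=r_0,\dots,r_{J-1}.$ By \eqref{E:mono} we have
$e(x,Lr_j)\le\epsilon$ for all $j,$ and $e(x,Lr_j)=e_{j-l}$ for $j>l.$ Summing
gives
\[
\mu_J+c\sum_{j=1}^Je_j
\le\mu_0+C\epsilon^{1/m}\Big((l+1)\epsilon+\sum_{j=1}^Je_j\Big).
\]
Once $C\epsilon^{1/m}\le\min\big(c/2,\,1/(l+1)\big),$ this gives
\eqref{E:iteration} for $J.$

The right side of \eqref{E:iteration} is $o(1),$ which proves
\eqref{E:summable}. At a Lebesgue point of $\Psi\circ u$ we have
$\mu_J\to\Psi(u(x)).$ So by \eqref{E:Psi}, $b|u(x)|^2\le\mu_0+\epsilon=o(1)$
almost everywhere on $B_{1/2}.$
\end{proof}

The constants so far depend on $p.$ This dependence is removed by compactness.

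\begin{cor}[Small energy]\label{C:small}
For each $\eta>0$ there is $\epsilon(\eta)>0,$ depending also on $Y$ and $m,$
such that a minimizing map on $B_1$ with energy at most $\epsilon(\eta)$
satisfies \eqref{E:summable} and has essential oscillation at most $2\eta$ on
$B_{1/2}.$
\end{cor}

\begin{proof}
Otherwise there is a sequence of counterexamples with energy tending to zero. A
subsequence converges in $L^2(B_1)$ to a constant $p\in Y,$ contradicting
Proposition~\ref{P:close}.
\end{proof}

For the dimension estimate we need to know where the points of nearly maximal
density can lie. Only weak limits of rescalings are used, so no compactness
theorem for minimizing maps is required.

\begin{lem}\label{L:plane}
Suppose $m\ge3,$ $\Theta(x)>0$ and $0<\sigma<1.$ There is $\nu>0$ such that for
every $r<\nu$ the set
\[
\{x'\in B_r(x)\;;\;\Theta(x')\ge\Theta(x)-\nu\}
\]
lies within distance $\sigma r$ of an affine plane of dimension $m-3$
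through $x.$
\end{lem}

\begin{proof}
Suppose not. Then there are $r_j\to0$ and points $z_{j,1},\dots,z_{j,m-2}$ of
$B_1,$ each at distance at least $\sigma$ from the span of its predecessors,
with
\[
\Theta(x+r_jz_{j,i})\ge\Theta(x)-1/j.
\]
Put $z_{j,0}=0$ and $u_j=u(x+r_j\,\cdot).$ By \eqref{E:mono} the $u_j$ are
bounded in $W^{1,2}$ on each ball. After passing to a subsequence they converge
locally to a map $v:\R^m\to Y,$ weakly in $W^{1,2}$ and strongly in $L^2.$ We
may also assume $z_{j,i}\to z_i,$ where $z_1,\dots,z_{m-2}$ are linearly
independent.

For any fixed $R,$ and any fixed small $s,$ monotonicity gives
\[
\limsup_je(x+r_jz_{j,i},Rr_j)\le\lim_je(x+r_jz_{j,i},s)=e(x,s).
\]
Letting $s\to0$ shows that the left side is at most $\Theta(x).$ So by
\eqref{E:mono},
\[
\int_{B_R(z_{j,i})}|(z-z_{j,i})\cdot\nabla u_j(z)|^2\,dz\to0.
\]
It follows that $(z-z_i)\cdot\nabla v=0$ for $i=0,\dots,m-2.$ Thus $v$ is
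homogeneous of degree zero and is invariant along a subspace of dimension
$m-2.$ A function on $\R^2$ which is homogeneous of degree zero and has locally
finite energy is constant, so $v\equiv p\in Y.$ Proposition~\ref{P:close},
applied to $u_j$ for large $j,$ now gives $\Theta(x)=0.$ This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\epsilon_0=\epsilon(1)$ in Corollary~\ref{C:small}, and suppose $u$ has
energy at most $\epsilon_0$ on $B_1.$ By \eqref{E:summable} and monotonicity,
\[
e(x,2^{-j}r_0)\le1/j,\quad x\in B_{1/2}.
\]
For $j\ge1/\epsilon(\eta)$ the corollary applies again, after scaling, on
$B_{2^{-j}r_0}(x).$ It bounds the essential oscillation of $u$ on the
concentric ball of half the radius by $2\eta.$ So $u$ has a continuous
representative on $B_{1/2},$ with a modulus depending only on $Y$ and $m.$

For a general minimizing map put $\Sigma=\{\Theta>0\}.$ If $x\notin\Sigma$ then
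$e(x,r)\le\epsilon_0$ for some $r,$ so $\Theta=0$ near $x$ and $u$ is
continuous near $x.$ Thus $\Sigma$ is closed. If $m=2$ it is empty, since then
$e(x,r)\to0$ at every point.

Let $m\ge3$ and $t>m-3,$ and fix a small $\sigma.$ For positive integers $i$
and $q,$ let $\Sigma_{i,q}$ consist of the $x\in\Sigma$ for which
Lemma~\ref{L:plane} holds with $\nu=1/i$ and $(q-1)/i<\Theta(x)\le q/i.$ These
countably many sets cover $\Sigma.$ If $x\in\Sigma_{i,q}$ and $r<1/i,$ then
$\Sigma_{i,q}\cap B_r(x)$ lies within $\sigma r$ of a plane of dimension $m-3.$
So it is covered by $C(m)\sigma^{3-m}$ balls of radius $4\sigma r$ centered in
$\Sigma_{i,q}.$ Choose $\sigma$ so that $C(m)\sigma^{3-m}(4\sigma)^t<1/2.$
Iterating the covering then shows that $\mathcal H^t(\Sigma_{i,q})=0.$ This
proves \eqref{E:dim}.

Finally let $m=3,$ and suppose that points $x_j\in\Sigma\setminus\{x\}$
converge to $x\in\Omega.$ Put $r_j=|x_j-x|$ and $u_j=u(x+r_j\,\cdot).$ As in
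Lemma~\ref{L:plane}, a subsequence converges to a map $v$ which is homogeneous
of degree zero, and $z_j=(x_j-x)/r_j\to z\in S^2.$ By homogeneity,
\[
s^{-1}\int_{B_s(z)}|\nabla v|^2\le C\int_{S^2\cap B_{2s}(z)}|\nabla v|^2
\to0\quad\text{as }s\to0.
\]
So along some sequence $s\to0,$ the maps $v(z+s\,\cdot)$ converge in $L^2(B_1)$
to a constant $p\in Y.$ By \eqref{E:mono} there is $\Lambda$ such that
$e(x_j,sr_j)\le\Lambda$ for all $s\le1$ and all large $j.$ Take the $\delta$
which Proposition~\ref{P:close} gives for $p,$ $\Lambda$ and $\eta=1.$ Choosing
first $s$ and then $j,$ we arrange that $u_j(z_j+s\,\cdot)$ satisfies the
hypotheses of that proposition. Then $\Theta(x_j)=0,$ a contradiction. So
$\Sigma$ is discrete.
\end{proof}

We close with two examples which show the limits of the results.

\begin{ex}[Horns]\label{X:horn}
For an integer $q\ge2$ let
\[
Y=\{(t,z)\in[0,1]\times\R^2\;;\;|z|=t^q\}.
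\]
Away from the tip, the metric is $(1+q^2t^{2q-2})\,dt^2+t^{2q}d\phi^2,$ where
$\phi$ is the polar angle of $z.$ A conformal parametrization by the unit disc
is $u(x)=(t,t^qx/|x|),$ with $t$ determined by
\[
\log\frac1{|x|}=\int_t^1(1+q^2s^{2q-2})^{1/2}s^{-q}\,ds.
\]
Its energy is twice the area of $Y.$

This map is minimizing. To see this, multiply the area form by a cutoff
function of $t$ with values in $[0,1]$ which vanishes near $t=0.$ The result is
$d(a(t)\,d\phi)$ with $a$ vanishing near $0,$ so it is the restriction to $Y$
of $d\alpha$ for a smooth compactly supported $1$-form $\alpha$ on $\R^3.$ For
any competitor $v,$
\[
\frac12\int|\nabla v|^2\ge\int v^*d\alpha=\int u^*d\alpha,
\]
and the right side tends to the area of $Y$ as the cutoff increases to $1.$

On the other hand $|u(x)-u(0)|$ is comparable to $(\log(1/|x|))^{-1/(q-1)}$ as
$x\to0.$ So $u$ is not H\"older continuous, and no fixed power of the logarithm
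serves as a modulus for all algebraic targets. Extending $u$ to be constant in
$m-2$ further variables gives, by slicing, a continuous minimizing map which
fails to be H\"older continuous along a set of dimension $m-2.$
\end{ex}

\begin{ex}[An oscillating horn]
Let $Y$ be the closure of the surface $|z|=t^2(2+\sin(1/t)),$ $0<t\le1,$ which
is not subanalytic. The radius has critical points accumulating at $t=0,$ and
the corresponding circles are closed geodesics. No function is strictly convex
along all of these, so the conclusions of Theorems A and C fail at the tip.
\end{ex}

\end{document}
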